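\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbf H}
\newcommand{\bR}{\mathbf R}
\newcommand{\bff}{\mathbf f}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\sM}{\mathsf M}
\newcommand{\fk}{\mathfrak k}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
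\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Prescribed mean curvature and stationary varifolds]{Prescribed mean curvature in high dimensions and smooth approximation of stationary varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed Riemannian manifold of any dimension at least four, every smooth function is the mean curvature of infinitely many smooth, closed, immersed hypersurfaces. We also prove that a varifold of codimension one is stationary if and only if it is a limit of normalized smooth, closed, connected, immersed minimal hypersurfaces. In any codimension, a homology class of degree at least three has a smooth immersed minimal representative as soon as it has a smooth immersed representative. No genericity is assumed.
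\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $h$ be a smooth function on a closed Riemannian manifold $M^m$. The boundary of a region $\Omega$ has mean curvature $h$ exactly when $\Omega$ is critical for
\[ \mathcal A^h(\Omega)=\Area(\partial\Omega)-\int_\Omega h. \]
The basic existence question is which $h$ occur as the mean curvature of a smooth closed hypersurface. Using min-max theory, Zhou and Zhu showed that when $3\le m\le7$ every constant occurs \cite{ZZ19}, and so does every function in an open dense set \cite{ZZ20}. The bound on $m$ comes from the regularity theory of stable minimal hypersurfaces.

In this article we remove the upper bound on the dimension and the restriction on $h$, in the class of immersed hypersurfaces.

\begin{theorem}\label{T:A}
Let $M^m$ be a closed Riemannian manifold with $m\ge4$. For every $h\in C^\infty(M)$ there are infinitely many smooth, closed, connected, two-sided, immersed hypersurfaces of mean curvature $h$, with distinct images.
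\end{theorem}

Together with the case $m=3$ of \cite{ZZ19}, this gives a smooth closed immersed hypersurface of any constant mean curvature in any closed manifold of dimension at least three.

The construction also controls where the hypersurfaces lie. Call $|\Si|/\Area(\Si)$ the \emph{normalized varifold} of $\Si$. A limit of normalized minimal hypersurfaces is stationary, and we show that this is the only constraint. Varifolds are not assumed to be rectifiable.

\begin{theorem}\label{T:B}
Let $M^m$ be closed and connected, with $m\ge4$. An $(m-1)$-varifold of mass one in $M$ is stationary if and only if it is a limit of normalized varifolds of smooth, closed, connected, immersed minimal hypersurfaces.
\end{theorem}

Our third result holds in every codimension.

\begin{theorem}\label{T:C}
Let $M^m$ be closed, connected and oriented, and let $3\le k<m$. If a class in $H_k(M;\mathbb Z)$ is represented by a closed oriented immersed submanifold, then for every metric on $M$ it is represented by infinitely many smooth, closed, connected, oriented, immersed minimal submanifolds.
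\end{theorem}

By Thom \cite{Thom}, the hypothesis holds for a positive multiple of every class, and for every class of codimension one or two. If $2k<m$ and the metric is generic, White's transversality theorem \cite{White} shows that the images of these submanifolds are embedded.

\begin{remark}
In general our submanifolds have self-intersections and very large area. Thus they do not replace the almost embedded solutions of \cite{ZZ19,ZZ20} where those are available. We do not treat $k=2$, because the proof uses the finite height of the $k$-dimensional catenoid.
\end{remark}

The earlier general existence results are variational. Almgren \cite{Alm65} found stationary integral varifolds in every codimension. In codimension one, Pitts \cite{Pitts} and Schoen--Simon \cite{SS} obtained minimal hypersurfaces that are smooth outside a set of codimension seven. Dey \cite{Dey} for constant $h$, and Bellettini--Wickramasekera \cite{BW} for $h\ge0$, proved existence in all dimensions, allowing a singular set of the same size. For generic metrics, smooth minimal hypersurfaces were found in dimension eight by Li--Wang \cite{LW}, and area-minimizing hypersurfaces are smooth up to dimension eleven \cite{CMSW}. Every integral homology class contains an area-minimizing current \cite{FF}, but in higher codimension the singularities of minimizers can survive perturbation of the metric \cite{Liu}.

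Some special stationary varifolds were known to be limits of embedded minimal hypersurfaces, for generic metrics and $m\le7$. Marques--Neves--Song \cite{MNS} obtained unions that equidistribute in $M$, and Song--Zhou \cite{SZ} obtained sequences that concentrate on a stable minimal hypersurface. See De Rosa--Halavati \cite{DH} for equidistribution of tangent planes by anisotropic methods.

\subsection{Gluing procedure}
The three theorems follow from one statement.

\begin{theorem}\label{T:main}
Let $M^m$ be closed, connected and oriented, and let $3\le k<m$. Let $V$ be a stationary $k$-varifold of mass one such that
\begin{equation}\label{E:growth}
\|V\|(B(x,r))\le Cr^{m-1}\quad\text{for all }x\in M,\ r>0.
\end{equation}
Assume that either
\begin{itemize}
\item[(a)] $h=0$ and $\Ga_0$ is a closed oriented immersed $k$-submanifold, possibly empty; or
\item[(b)] $k=m-1$, $h\in C^\infty(M)$ and $\Ga_0=\emptyset$.
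\end{itemize}
Then $V$ is a limit of normalized varifolds of smooth, closed, connected, oriented, immersed $k$-submanifolds that have mean curvature $h$ and are homologous to $\Ga_0$.
\end{theorem}

When $k=m-1$, \eqref{E:growth} follows from the monotonicity formula \cite[5.1]{Allard}. This gives Theorem \ref{T:B}. For Theorems \ref{T:A} and \ref{T:C}, take $V$ to be the Liouville measure on the Grassmann bundle. It has full support, so the approximating sequence has infinitely many images. If $M$ is not orientable, Theorems \ref{T:A} and \ref{T:B} follow by passing to the orientation cover. We do not know whether \eqref{E:growth} is needed in higher codimension.

We now describe the proof. We first construct a compact minimal hypersurface $Y\subset\R^{k+1}$ that extends by reflection across each boundary component. Many tiny copies of $Y$, equidistributed in position and direction, can be joined along their boundaries to form a closed and nearly minimal submanifold of $M$. We add $\Ga_0$ and many small flat ellipsoids whose total varifold is close to a multiple of $V$. At the scale of the copies of $Y$, these added sheets are nearly flat.

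Next we join nearly tangent sheets by still smaller catenoidal necks, chosen at random. A neck acts as a spring: it pulls its two sheets together with a force that grows with the gap. The forces on each sheet cancel on average, while the stiffnesses add. As a result, the only deformations of small energy come from ambient vector fields. These satisfy an elliptic system on $M$ that depends on the stiffness. For large stiffness its kernel consists of the Killing fields, for any metric. A fixed point argument then gives an exact solution.

Several ingredients have well-known sources. Gluing by catenoidal necks goes back to Kapouleas \cite{Kap}, and constructions with many necks appear in \cite{KM,CS}. Higher-dimensional half-catenoids were attached to minimal hypersurfaces by Fakhi--Pacard \cite{FP}. The idea of closing up equidistributed pieces by a matching is taken from Kahn--Markovic \cite{KaMa}, and our use of random matchings follows Alon--Roichman \cite{AR}. The density of necks is the critical one of Cioranescu--Murat \cite{CM}. The linear estimate uses the compactness method of Avellaneda--Lin \cite{AL}.

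\subsection{Outline of the paper}
Section \ref{S:not} fixes notation. Section \ref{S:pre} contains the construction of one neck and three other preliminary results, two of which are proved in the appendices. In Section \ref{S:model} we study the Euclidean model of the linearized equation. Section \ref{S:config} builds the initial configuration, and Section \ref{S:lin} proves the linear estimate. Theorem \ref{T:main} is proved in Section \ref{S:nonlin}.

\section{Notation}\label{S:not}

Throughout, $M$, $k$, $h$ and $\Ga_0$ are as in Theorem \ref{T:main}, and
\[ q=m-k,\qquad \al=\frac1{100k},\qquad \omega=\Area(S^{k-1}). \]
We write $\Fr$ for the bundle of all orthonormal frames of $M$, and $\Gr$ for the bundle of oriented $k$-planes. These bundles and $M$ carry their natural probability measures. Varifolds are regarded as measures on $\Gr$ that are even under change of orientation, and a plane is identified with its orthogonal projection. The space of Killing fields is $\fk$, and $X_\fk$ is the $L^2$-projection of $X$ to $\fk$. The trace-free symmetric parts of a matrix $E$ and of $\nabla X$ are $E^\circ$ and $\nabla^\circ X$. The isometry group of $\R^m$ is $G$, and $r_e$ is the reflection in $e^\perp$. For a unit vector $n$ put
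\[ C(n)=I+(k-2)\,n\otimes n,\qquad |u|_n^2=\ip{C(n)u}{u}. \]

For a submanifold, $A$ is the second fundamental form, $A_n=\ip An$, and $\bH$ is the mean curvature vector. We put $\bH_h=\bH+h\nu$, where $\nu$ is the oriented unit normal if $q=1$, and the second term is absent if $q>1$. Our goal is $\bH_h=0$. For an ambient vector field $X$ and an orthonormal tangent basis $e_i$, let
\begin{equation}\label{E:B}
\cB X=2\sum_{i,j}\ip{\nabla_{e_i}X}{e_j}A(e_i,e_j)-\sum_i\big(\nabla^2_{e_i,e_i}X+\Rm(X,e_i)e_i\big)^\perp .
\end{equation}
We use three standard variation formulas.
\begin{itemize}
\item[(V1)] If the metric varies by $L_Xg$, then $\bH$ varies by $-\cB X+O(|\bH||\nabla X|)$.
\item[(V2)] If a closed $\Si$ varies by a normal field $u$, then $\int_\Si\dv_\Si X$ varies by $\int_\Si\big(\ip u{\cB X}+O(|\bH||u||\nabla X|)\big)$.
\item[(V3)] On a minimal submanifold of $\R^m$ with Jacobi operator $J$, we have $-JX^\perp=\cB X$.
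\end{itemize}
Finally, $p'$ is the exponent dual to $p$, and $W^{-1,p}=(W^{1,p'})^*$.

\section{Preliminaries}\label{S:pre}

\subsection{Catenoidal necks}
Let $e\in\R^q$ be a unit vector. The catenoid in $\R^k\times\R e$ with waist radius one has two ends. They are the graphs of
\[ \pm\Big(a_0-\frac{|x|^{2-k}}{k-2}+O(|x|^{4-3k})\Big)e,\qquad a_0=\int_1^\infty\frac{dt}{\sqrt{t^{2k-2}-1}}. \]
The next lemma replaces a neck by source terms on the two sheets that it joins.

\begin{lemma}[Neck lemma]\label{L:neck}
Let $0<\tau<\rho\le1$, with $L=\rho/\tau$ sufficiently large, and let $\zeta>0$ be sufficiently small. Suppose that a metric $g$ and a function $h$ on $B_{4\rho}\subset\R^k\times\R^q$ satisfy
\[ \rho^j|\partial^j(g-g_{\rm eucl})|+\rho^{j+1}|\partial^jh|\le\zeta/L\qquad(0\le j\le4). \]
Let $D^\pm$ be oppositely oriented graphs of $v^\pm:B^k_\rho\to\R^q$, where
\[ v^\pm(0)=\pm a_0\tau e,\qquad |\partial v^\pm|+\rho|\partial^2v^\pm|+\rho^{1+\al}[\partial^2v^\pm]_\al\le\zeta. \]
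Then there are an oriented $C^{2,\al}$ cylinder $\mathcal N$ that agrees with $D^+\cup D^-$ near its boundary, compactly supported normal fields $S^\pm$ on $D^\pm$, and a vector $\lambda\in\R^k$, with the following properties.
\begin{itemize}
\item[(i)] For a fixed radial $\psi\in C^\infty_c(B_1^k)$ of integral one,
\[ S^\pm=\mp\,\omega\tau^{k-1}\rho^{-k}\Big(\psi(x/\rho)e+O\big((\zeta+L^{-1})L^\al\big)\Big), \]
with the error measured in $C^\al$ in the variable $x/\rho$.
\item[(ii)] $\lambda=\partial\ip{v^+-v^-}{e}(0)+O(\zeta^2+\zeta/L)$.
\item[(iii)] If $\lambda=0$, then $\int_{\mathcal N}|\bH_h|\le C\sum_\pm\int_{D^\pm}|\bH_h+S^\pm|$.
\item[(iv)] For a function $\Phi$ of position and tangent plane, the integrals of $\Phi$ over $\mathcal N$ and over $D^+\cup D^-$ differ by at most $C\tau^{k-1}\rho L^\al\|\Phi\|_{C^1}$.
\item[(v)] Near the waist, $\tau^{-1}\mathcal N$ is $C\zeta$-close to the catenoid in $C^2$. If the data are symmetric under $r_e$, so is $\mathcal N$.
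\end{itemize}
The constants depend only on $m$. Moreover $(\mathcal N,S^\pm,\lambda)$ depends continuously on the data in $C^2\times C^0\times\R^k$, where $v^\pm$ has the $C^2$ topology.
\end{lemma}

\begin{proof}
Rescale so that $\tau=1$, and let $r=|x|$. On the catenoid, let $C^{j,\al}_\beta$ be the usual weighted space of normal fields of size $O(r^\beta)$. The operator
\[ J:C^{2,\al}_{2-k+\al}\to C^{0,\al}_{-k+\al} \]
is a compact perturbation of the invertible operator $\Delta$. Its range is the annihilator of its kernel.

The kernel is spanned by $Z_i=\partial_i^\perp$, $1\le i\le k$ (cf.\ \cite{FP}). Indeed, the components orthogonal to $\R^k\times\R e$ are decaying harmonic functions, so they vanish. For the remaining component we separate variables. Mode zero is spanned by vertical translation and dilation, and no combination of these decays at both ends. Mode one has the positive decaying solution $r^{1-k}$. Comparison with it excludes all other decaying solutions in modes $\ge1$. Choose symmetric fields $\tilde Z_i$ supported in $\{r\le3\}$ and $L^2$-dual to the $Z_i$. Then $(w,\lambda)\mapsto Jw+\omega\sum\lambda_i\tilde Z_i$ is an isomorphism, once we require $w\perp\tilde Z_i$.

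Fix a symmetric bundle transverse to the catenoid that equals $\R^q$ for $r\ge2$. We make displacements in this bundle, and write $\cM$ for the pairing of $\bH_h$ with it. Let $\chi^\pm$ be cutoffs on the two ends, equal to $0$ for $r\le3$ and to $1$ for $r\ge4$. On $\{r\le L\}$, displace the catenoid by $\sum\chi^\pm(v^\pm-v^\pm(0))+w$. Call the result $\mathcal C_w$, and put
\[ \mathcal G(w)=\cM(\mathcal C_w)-\sum_\pm\chi^\pm\cM(D^\pm). \]
For $r\ge4$ this is the difference of the values of a quasilinear operator at $v^\pm+\phi^\pm$ and at $v^\pm$. Here $\phi^\pm$ is $w$ plus the decaying part of the catenoid. Taylor's formula therefore gives, in the weighted norms,
\[ \mathcal G(w)=Jw+\mathcal G_1+O(\zeta^2+\zeta/L)\qquad\text{for }\|w\|\le C\zeta, \]
where $\mathcal G_1=O(\zeta)$ is linear in $v^\pm-v^\pm(0)$. It also shows that $\mathcal G-J$ has Lipschitz constant $O(\zeta)$ on this ball. Extend $\mathcal G(w)-Jw$ beyond $r=L$ by a fixed scale-invariant extension operator. The contraction principle gives a unique solution of $\mathcal G(w)=-\omega\sum\lambda_i\tilde Z_i$ in this sense with $\|w\|\le C\zeta$. Uniqueness and compactness give continuity and (v).

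Pair the equation with $Z_i$. We may replace $v^\pm-v^\pm(0)$ by its linear part $l^\pm$, at a cost of $C(\zeta/L)\int_1^\infty r^{1-k}dr$. The region $r\ge L$ contributes $O(\zeta/L)$. For linear data, $\mathcal G_1=J(\sum\chi^\pm l^\pm)^\perp$. On the ends, $Z_i=\mp x_ir^{-k}e$ to leading order. So Green's formula gives
\[ \int\ip{\mathcal G_1}{Z_i}=-\omega\,\partial_i\ip{l^+-l^-}{e}, \]
which proves (ii).

Let $\chi$ be a cutoff equal to $1$ on $[0,2/3]$ and to $0$ near $1$. Define $\mathcal N$ by replacing $\phi^\pm$ with $\chi(r/L)\phi^\pm$. Let $S^\pm$ have vertical component $\cM(\mathcal N)-\cM(D^\pm)$ for $r\ge L/2$, and vanish elsewhere. If $\lambda=0$, then $\cM(\mathcal N)=\sum\chi^\pm(\cM(D^\pm)+S^\pm)$, which gives (iii). The leading term of $S^\pm$ is $\Delta(\chi\phi^\pm)$. This gives (i), with $\psi=\Delta(\chi r^{2-k})/((k-2)\omega)$ away from the origin. Finally, (iv) follows by integrating $|\partial\phi^\pm|+|\phi^\pm|/r\le Cr^{1-k+\al}$.
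\end{proof}

In both of our applications $\tau\to0$, with $\tau^{1-100\al}\le\rho\le C\tau^{1/3}$ and $\zeta\le C\rho\tau^{-3\al}$. We will make $\lambda$ vanish using a parameter of size at most $t_*=(\rho^2+\tau)\tau^{-10\al}$. Note that
\begin{equation}\label{E:tstar}
\zeta^2+\zeta/L+\tau^{1-3\al}=o(t_*),\qquad t_*=o(\rho),\qquad t_*^2\le\tau^{1+6\al}.
\end{equation}

\subsection{The building block}

\begin{proposition}\label{P:block}
There is a compact, connected, oriented, immersed minimal hypersurface $Y\subset\R^{k+1}$ with nonempty boundary and $\det A\not\equiv0$ with the following property. Each component of $\partial Y$ lies in a hyperplane, and $Y$ extends smoothly across it by reflection in that hyperplane.
\end{proposition}

The proof is in Appendix \ref{A:block}. We fix $Y\subset\R^{k+1}\subset\R^m$ and call these reflections, extended to $\R^m$, its \emph{mirrors}. The parallel frame $(\nu,e_{k+2},\dots,e_m)$ identifies each normal space $N_y$ with $\R^q$.

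\subsection{Smooth stationary varifolds}
Let $\mathbb E\subset\R^{k+1}$ be an ellipsoid and let $\varpi$ be a smooth function on $\Fr$. Take the product of $\varpi\,dz$ with the normalized area of $\mathbb E$, and push it forward by $(z,y)\mapsto z(T_y\mathbb E)$. The result is a varifold with a smooth even density $f$ on $\Gr$. We say that $f$ is \emph{generated by} $(\mathbb E,\varpi)$.

\begin{proposition}\label{P:smooth}
A stationary varifold satisfying \eqref{E:growth} is a weak limit of stationary densities generated by pairs $(\mathbb E,\varpi)$ with $\varpi>0$.
\end{proposition}

The proof is in Appendix \ref{A:smooth}. From now on we fix such a density $f>0$. Since $f$ may be multiplied by a large constant, it suffices to prove Theorem \ref{T:main} when $V$ is the normalization of the stationary density $1+f$.

The second variation of this varifold is $\cE(X,Z)=\int_{\Gr}\cE_P(X,Z)(1+f)$, where
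\begin{multline*}
\cE_P(X,Z)=\sum_i\ip{(\nabla_{e_i}X)^\perp}{\nabla_{e_i}Z}+\dv_PX\,\dv_PZ\\
-\sum_{i,j}\ip{\nabla_{e_i}X}{e_j}\ip{\nabla_{e_j}Z}{e_i}-\sum_i\ip{\Rm(X,e_i)e_i}{Z}.
\end{multline*}

\begin{lemma}\label{L:macro}
For all sufficiently small $b>0$ and all $1<p<\infty$, the form
\[ \cE_b(X,Z)=\cE(X,Z)-b\int_M\ip{\nabla^\circ X}{\nabla^\circ Z}+\int_M g(X_\fk,Z) \]
defines an isomorphism $W^{1,p}(TM)\to W^{-1,p}(TM)$.
\end{lemma}

\begin{proof}
The symbol of $\cE$ is $\int|P\xi|^2|X^\perp|^2(1+f)\,dP$, which is positive. So for small $b$ the system is symmetric and strongly elliptic, and we only need to prove injectivity.

By stationarity, $\cE(X,Z)$ is the derivative of the first variation along $Z$ when the metric varies by $L_Xg$. If $L_Xg=2\phi g$, this gives
\begin{equation}\label{E:conf}
\cE(X,Z)=k\int(\phi\dv_PZ+Z\phi)(1+f)=k\int\ip{(\nabla\phi)^\perp}{Z}(1+f).
\end{equation}
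In particular $\cE(\fk,\cdot)=0$, so the kernel of $\cE_b$ is orthogonal to $\fk$.

Suppose that $X_i$ is in the kernel of $\cE_{b_i}$, with $\|X_i\|_2=1$ and with distinct $b_i\to0$. By symmetry, $\nabla^\circ X_i\perp\nabla^\circ X_j$ for $i\ne j$. A subsequence converges smoothly to some $X\perp\fk$ with $\|X\|_2=1$, $\nabla^\circ X=0$ and $\cE(X,\cdot)=0$. Taking $Z=\nabla\phi$ in \eqref{E:conf} shows that $\phi=\dv X/m$ is constant, hence zero. So $X\in\fk$, a contradiction.
\end{proof}

\section{The Euclidean model}\label{S:model}

In this section we study the equation that will arise as the local limit of the linearized problem.

\subsection{Half-turns}
Let $\mathcal T$ be the set of triples $\theta=(y,e,n)$, where $y$ is an interior point of $Y$ and $e\in T_y=T_yY$, $n\in N_y$ are unit vectors. It carries a natural probability measure $d\theta$. Let $\gamma_\theta\in G$ be the half-turn that fixes $y$ and has linear part $r_er_n$.

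Call $\theta$ \emph{good} if $A_n$ and $A_n+r_eA_nr_e$ are nondegenerate. The second form is $2A_n$ when $e$ is a principal direction. So by analyticity almost every $\theta$ is good. Fix compact sets $\Theta_s$, $s\ge1$, that increase to the good set, have positive measure, and are invariant under $n\mapsto-n$.

\begin{lemma}\label{L:gen}
For some $N$, the map $(\theta_1,\dots,\theta_N)\mapsto\gamma_{\theta_1}\cdots\gamma_{\theta_N}\in G$ is a submersion almost everywhere.
\end{lemma}

\begin{proof}
For a word $w$ with product $\gamma_w$, let $\mathfrak a(w)\subset\mathfrak g$ be the right-translated image of the differential. Then $\mathfrak a(ww')=\mathfrak a(w)+\operatorname{Ad}_{\gamma_w}\mathfrak a(w')$. Hence the span $\mathfrak h$ of all the $\mathfrak a(w)$ is invariant under every $\operatorname{Ad}_{\gamma_\theta}$, and $\mathfrak a(w)=\mathfrak h$ for a word of maximal rank.

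Products of two half-turns at $y$ generate the rotation groups $SO(T_y)$ and $SO(N_y)$ about $y$. So the normalizer of $\mathfrak h$ contains their Lie algebras, for every $y$. Differentiate $\mathfrak{so}(T_y)$ as $y$ moves in a principal direction with curvature $\kappa$. This shows that the normalizer contains $e+\kappa\,e\wedge\nu$ for every $e\in T_y$, where $e$ denotes a translation and $e\wedge\nu$ a rotation about $y$. Where $A\ne0$ there are two distinct values of $\kappa$, so the normalizer is all of $\mathfrak g$.

Varying $e$ shows that the ideal $\mathfrak h$ contains a plane rotation. The conjugates of a plane rotation span $\mathfrak g$, so $\mathfrak h=\mathfrak g$. The lemma follows by analyticity, since $\gamma_\theta$ is even in $n$ and $\mathcal T/(n\sim-n)$ is connected.
\end{proof}

\subsection{The model operator}
A \emph{field} is a pair $(w_1,w_2)$. Here $w_1(z,\cdot)$, for $z\in G$, is a normal field on $Y$, regarded as a field on the copy $z(Y)$. We glue $z(Y)$ to $z\gamma(Y)$ for every mirror $\gamma$, and require $w_1$ to match along the common boundary. The second component $w_2(x,P)\in P^\perp$ is defined for $x\in\R^m$ and oriented planes $P$. Orient $z(Y)$ by $\det R$ times the transported orientation, where $R$ is the linear part of $z$. Let $P(R,y)$ be its tangent plane at $z(y)$, with the \emph{opposite} orientation.

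Given a smooth function $f_0(P)>0$, consider the energy
\begin{equation}\label{E:energy}
\begin{split}
&\int_G\!\int_Y\big(|\nabla w_1|^2-|\ip A{w_1}|^2\big)
+\frac s2\int_G\!\int_{\Theta_s}|w_1(z,y)-r_nw_1(z\gamma_\theta,y)|_n^2\\
&\quad+\int_G\!\int_{\Theta_1}\big|w_1(z,y)-R^{-1}w_2(z(y),P(R,y))\big|_n^2+\iint|\nabla_Pw_2|^2f_0\,dx\,dP .
\end{split}
\end{equation}
Here $\nabla_P$ is the derivative in $x$ along $P$, and all compact factors have mass one. Let $\cL_\infty$ be the associated operator. For an ambient vector field $X$ the two differences in \eqref{E:energy} vanish on $X^\perp$. So $\cL_\infty X^\perp=\cB X$ by (V3).

We use $(x,R,y)$, with $x=z(y)$, as coordinates for $w_1$. On fields $e^{i\xi\cdot x}u$ with $u$ independent of $x$, the energy per unit volume is a Hermitian form $Q_s(\xi)[u]$, polynomial in $\xi$. Its domain $\mathcal H$ does not depend on $\xi$: it consists of $u_1\in L^2(O(m);H^1(Y))$ satisfying the matching conditions, and $u_2\in L^2$. We call $u=X^\perp$ a \emph{constant} if $X$ is a constant vector. For a matrix $E$ we write $\cB E$ for $\cB(x\mapsto Ex)$. Its components are $2\ip A{R^{-1}ER}$ and $0$.

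\begin{proposition}\label{P:model}
For all large $s$ the following hold, for any $f_0$.
\begin{itemize}
\item[(i)] $Q_s(\xi)$ is coercive on $\mathcal H$ for each $\xi\ne0$.
\item[(ii)] The kernel of $Q_s(0)$ is the space of constants, and $Q_s(0)$ is coercive modulo constants.
\item[(iii)] There is a unique $\chi_E\in\mathcal H$ with $\cL_\infty\chi_E=-\cB E$ whose first component is orthogonal to the constants. It does not depend on $f_0$, and
\[ \ip{\chi_E}{\cB E'}=-b(s)\ip{E^\circ}{E'^\circ},\qquad b(s)>0,\qquad\lim_{s\to\infty}b(s)=0. \]
\end{itemize}
\end{proposition}

\begin{proof}
Let $Q^0$ be the form coming from the first term of \eqref{E:energy}, and $Q^1_s$ the form coming from the first two terms. In Steps 1--3 we write $u$ for $u_1$, and put $U(R,y)=Ru(R,y)$. The maps $r_er_n$ generate $H_y=S(O(T_y)\times O(N_y))$. So the second term vanishes for all $s$ exactly when $U(\cdot,y)$ is right $H_y$-invariant for almost every $y$. We then call $u$ \emph{invariant}. Since $A$ is trace-free, $\cB E$ has zero average over $SO(T_y)$. Hence it is orthogonal to all invariant fields.

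\medskip\noindent\textbf{Step 1:} \textit{For invariant $u$ we have}
\[ Q^0(\xi)[u]=Q^0(0)[u]+\int|(R^{-1}\xi)^\top|^2|u|^2\quad\textit{and}\quad Q^0(0)[u]\ge0, \]
\textit{with $Q^0(0)[u]=0$ only for constants.}

Left convolution on $O(m)$ preserves invariance and the matching conditions, and $Q^0(0)$ is left invariant. So we may assume that $u$ is smooth in $R$. Let $e_j$ be principal directions at $y$, with curvatures $\kappa_j$. Let $\partial_\Omega$ denote the derivative along $R\exp(t\Omega)$. As $y$ moves along $e_j$, the group $H_y$ is conjugated by the infinitesimal rotation $\kappa_je_j\wedge\nu$. Hence the $j$-th derivative in $Q^0(\xi)$ is
\[ D_j+\kappa_j(\partial_{e_j\wedge\nu}U)^\perp+i\ip\xi{Re_j}U, \]
where $D_j=(\partial_{e_j}U-\kappa_j\partial_{e_j\wedge\nu}U)^\perp$ is $H_y$-invariant. Under $H_y$ the three terms transform by the trivial representation, by $T_y\otimes N_y$, and by $T_y$. As $k\ge3$, no two of these have a common irreducible summand. So the three terms are orthogonal in $L^2(O(m))$.

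The function $\phi=\ip U{R\nu}$ satisfies $\partial_{e_j\wedge\nu}\phi=\ip{\partial_{e_j\wedge\nu}U}{R\nu}$. It changes sign under $r_{e_j}r_\nu$, which is the rotation by $\pi$ generated by $e_j\wedge\nu$. Wirtinger's inequality gives $\int|\partial_{e_j\wedge\nu}\phi|^2\ge\int|\phi|^2$. Since $|\ip Au|^2=\sum\kappa_j^2|\phi|^2$, both formulas follow.

Suppose that $Q^0(0)[u]=0$ and $A(y)\neq0$, and put $\phi_n=\ip U{Rn}$. By invariance,
\[ \partial_{e\wedge n}^2\phi_n=-\phi_n,\qquad \partial_{e\wedge n'}\phi_n=0 \]
for all unit $e\in T_y$ and orthonormal $n,n'\in N_y$. So on each component of $O(m)$, $\phi_n$ depends only on $Rn$, and it satisfies $\phi_n''=-\phi_n$ on great circles. It is therefore linear, and $U=X(y)^\perp$. From $D_j=0$ we see that $X(y)$ is constant. The matching condition makes it the same on the two components of $O(m)$.

\medskip\noindent\textbf{Step 2:} \textit{Suppose that $s_i\to\infty$, $\|u_i\|_2=1$ and $Q^1_{s_i}(\xi_i)[u_i]\le C$. Then along a subsequence $\xi_i\to\xi$ and $u_i\to u$ in $L^2$, where $u$ is invariant and $Q^0(\xi)[u]\le\liminf Q^1_{s_i}(\xi_i)[u_i]$.}

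The second term of \eqref{E:energy} is the form of $\sV-\sW$, where
\begin{equation}\label{E:VW}
\sV(y)=s\int_{\Theta_{s,y}}C(n),\qquad \sW w(z,y)=s\int_{\Theta_{s,y}}C(n)r_nw(z\gamma_\theta,y),
\end{equation}
and $\Theta_{s,y}$ is the fibre over $y$. We have $\sV\ge s|\Theta_{s,y}|\nearrow\infty$ almost everywhere. So the first Neumann eigenvalue $\mu(s)$ of $-\Delta-|A|^2+s|\Theta_{s,y}|$ on $Y$ tends to infinity.

For bounded real $\phi$, let $T_\phi=\int\phi(\theta)U_{\gamma_\theta}d\theta$, where $U_\gamma$ is right translation. This operator is self-adjoint. By Lemma \ref{L:gen}, $T_\phi^N$ is convolution with a function in $L^1(G)$. On plane waves of frequency $\xi$, such a convolution is a compact operator on $L^2(O(m))$ whose norm tends to zero as $|\xi|\to\infty$. The same then holds for $T_\phi$. Now approximate functions of $y$ by their means on a fine partition of $Y$. It follows that $\sW$ is a compact form in $\tilde u=e^{i\xi\cdot Ry}u\in L^2(O(m);H^1(Y))$, which is norm continuous in $\xi$ and tends to zero at infinity.

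The $\tilde u_i$ are bounded in this space, and $Q^1_s$ increases with $s$. If $|\xi_i|\to\infty$ we would get $\mu(s)\le C$ for all $s$. So we may assume $\xi_i\to\xi$ and $u_i\rightharpoonup u$. Lower semicontinuity shows that $u$ is invariant. For each $s$,
\[ \mu(s)\limsup\|u_i-u\|_2^2\le\limsup Q_s^1(\xi_i)[u_i-u]\le C-Q^0(\xi)[u]\le C. \]
So the convergence is strong, and the assertion follows.

\medskip\noindent\textbf{Step 3:} \textit{Positivity of $Q^1_s$.}

Steps 1 and 2 have three consequences for large $s$.
\begin{itemize}
\item $Q^1_s(0)[w]\ge c\|w\|_{\mathcal H}^2$ for $w$ orthogonal to the constants, with $c$ independent of $s$.
\item $|\ip{\cB E}w|^2\le b_1(s)|E|^2Q_s^1(0)[w]$ with $b_1(s)\to0$, because weak limits are invariant.
\item Given $\delta>0$, $Q_s^1(\xi)$ is coercive for $|\xi|\ge\delta$ and $s\ge s(\delta)$.
\end{itemize}
For $0<|\xi|\le\delta$ write $u=X^\perp+w$, with $X$ constant and $w$ orthogonal to the constants. If $\delta$ is small, independently of $s$, then
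\[ Q^1_s(\xi)[X^\perp]\ge c|\xi|^2|X|^2,\qquad Q^1_s(\xi)[w]\ge\tfrac12Q_s^1(0)[w]. \]
By (V3), the cross term is at most $C(\sqrt{b_1(s)}+\delta)\,|\xi||X|\,Q^1_s(0)[w]^{1/2}$. Choosing first $\delta$ and then $s$ gives coercivity for all $\xi\ne0$.

\medskip\noindent\textbf{Step 4:} \textit{Conclusion.}

The last two terms of \eqref{E:energy} are nonnegative, and the third is at least $c\|u_2\|_2^2-C\|u_1\|_2^2$. This proves (i), (ii) and the existence of $\chi_E$. The form $Q_s(0)$ does not involve $f_0$. It is invariant under the left action of $O(m)$, where the action on oriented planes is twisted by the determinant. The field $\cB E$ depends only on $E^\circ$, and it is nonzero if $E^\circ\neq0$. Since the trace-free symmetric matrices form an irreducible representation, we obtain the formula in (iii), with $0<b(s)\le b_1(s)$.
\end{proof}

\begin{corollary}\label{C:Liouville}
Let $w$ be a weak solution of $\cL_\infty w=0$. Suppose that the $L^2$ norms of $w_1$, $\nabla w_1$ and $w_2$ over the unit ball at $x$ are $O((1+|x|)^\beta)$, with $\beta<2$. Then $w=(X_0+Ex)^\perp+\chi_E$ for some vector $X_0$ and matrix $E$.
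\end{corollary}

\begin{proof}
As a function of $x$, $w$ is an $\mathcal H$-valued tempered distribution. By (i) its Fourier transform is supported at the origin. So $w$ is a polynomial in $x$, of degree at most one. By (ii) its linear part is $(Ex)^\perp$ for some $E$. The rest is determined by (ii) and (iii).
\end{proof}

\section{The initial configuration}\label{S:config}

In this section we construct a nearly minimal immersion and choose the positions of the necks. We will fix an exponent $p$ depending only on $m$, then a large $s$, and finally let $\tau\to0$. Constants may depend on everything except $\tau$ unless we say otherwise. Put
\begin{equation}\label{E:par}
\ep=\tau^4,\qquad 2s\,d^k=\frac{\omega\tau^{k-2}}{2a_0},\qquad \rho=\frac d{\log(1/\tau)}.
\end{equation}
Thus $d$ is comparable to $\tau^{1-2/k}$. \emph{From now on we use the metric $\ep^{-2}g$, unless $g$ is mentioned.}

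\subsection{Frames}
Let $z\in\Fr$ and $\gamma(x)=Rx+a$. Define $z\gamma$ by transporting $z\circ R$ along the geodesic $\exp(tz(a))$, $0\le t\le1$. The map $z\mapsto z\gamma$ preserves the measure, and it is an involution if $\gamma$ is. On bounded sets,
\begin{equation}\label{E:exp}
\exp_{z\gamma}=\exp_z\circ\,\gamma+O(\ep^2)\quad\text{in every }C^j.
\end{equation}
In normal coordinates, $\Fr$ converges locally smoothly to $G$, and this operation converges to right multiplication.

Let $\gamma^\tau_\theta$ be the half-turn with linear part $r_er_n$ that fixes $y+a_0\tau n$. We define $T_\phi$ on $\Fr$, and $\sW$ on $\Fr\times Y$, as in Section \ref{S:model} but with $\gamma_\theta^\tau$. Let $\sM_\delta$ be a smooth mollifier on $\Fr$ at scale $\delta$.

\begin{lemma}\label{L:compact}
Let $1<r<\infty$. As $\tau\to0$ and then $\delta\to0$, the norm of $T_\phi(1-\sM_\delta)$ on $L^r(\Fr)$ tends to zero. So does the norm of $\sW(1-\sM_\delta)$ as a bilinear form on $L^r(\Fr;W^{1,r}(Y))\times L^{r'}(\Fr;W^{1,r'}(Y))$.
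\end{lemma}

\begin{proof}
Approximate $\phi^{\otimes N}$ in $L^1$ by a smooth function compactly supported in the set of regular points of Lemma \ref{L:gen}. For small $\tau$, this writes $T_\phi^N$ as an operator of small norm plus an operator whose kernel has bounded range and is uniformly bounded in $C^1$. So $T_\phi^N(1-\sM_\delta)$ is small on $L^2$. Self-adjointness gives $\|T_\phi u\|^N\le\|T_\phi^Nu\|\,\|u\|^{N-1}$, which settles $r=2$. The other exponents follow by interpolation. For $\sW$, take means on a fine partition of $Y$.
\end{proof}

\subsection{The sheets}
Partition $\Fr$ into at most $\ep^{-C(m)}$ \emph{cells} of equal measure and of diameter at most $\ep^2$ (see \cite{GL}). Let $\Pi$ denote averaging on cells. Divide each cell into $2n_0$ labelled subcells of equal measure, where $n_0=\lceil\ep^{-C_1}\rceil$ and $C_1=C_1(m)$ is large. Let $\cI$ be the set of subcells, and pick a frame $z_v$ in each $v\in\cI$. Functions on $\cI$ are regarded as functions on $\Fr$. Fix $p>m+1$, depending only on $m$, such that for small $\tau$
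\begin{equation}\label{E:p}
1-k/p>\al,\qquad |\cI|^{1/p}\le\tau^{-\al/2}.
\end{equation}

Let $\gamma\in G$ be an involution. The matrix of $\Pi U_\gamma\Pi$ on the cells is symmetric and doubly stochastic. By Birkhoff's theorem it is the mean of a random permutation $\pi$. Independently, split the labels at random into ordered pairs $(a,a')$. Put $\sigma(c,a)=(\pi c,a')$ and $\sigma(c,a')=(\pi^{-1}c,a)$. Then $\sigma$ is an involution of $\cI$ without fixed points, and
\begin{equation}\label{E:sigma}
\dist(z_{\sigma v},z_v\gamma)\le C\ep^2,\qquad \|\operatorname{mean}(\sigma)-\Pi U_\gamma\Pi\|_{L^2\to L^2}\le1/n_0 .
\end{equation}

For each mirror choose one such $\sigma$. Glue $\{v\}\times Y$ to $\{\sigma v\}\times Y$ along the corresponding boundary component. We obtain a closed manifold $\Si_B$, made of \emph{blocks}. By reflection it inherits from $Y$ a smooth metric, a trivial normal bundle and the operator $J$. We orient the block $v$ by the sign of $z_v$; these orientations are compatible. By \eqref{E:exp} and \eqref{E:sigma}, the maps $\exp_{z_v}|_Y$ and their normal frames can be patched together with errors $O(\ep^2)$ in every $C^j$. This gives an immersion of $\Si_B$. It is null-homologous: coning off the boundaries of the blocks writes it as a sum of cycles in small balls.

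All integrals over submanifolds are from now on divided by $|\cI|\Area(Y)$. Let $\Ga$ be the disjoint union of the following immersed submanifolds.
\begin{itemize}
\item One copy of $\Ga_0$.
\item Ellipsoids $\exp_z(\tau^{-2}\mathbb E)$, in pairs with opposite orientations. We use one frame $z$ from each cell $c$. The number of pairs is chosen so that their total Euclidean area, normalized as above, is $\int_c\varpi$ up to rounding.
\item In case (b) only, \emph{anchors}. These are outward oriented geodesic spheres of a small fixed $g$-radius $r_0$, of total area $\tau^{3/2}$. Their centres are distributed in the same way, with density proportional to $\phi_0=h+\sup|h|+1$.
\end{itemize}
Put $\Si_0=\Si_B\sqcup\Ga$, and let $F_0$ be the resulting immersion. On $\Ga$ let $J$ be the normal Laplacian. In every $C^j$ we have $A=O(\tau^2)$ on $\Ga$, and $\bH=O(\tau^2)$ on all of $\Si_0$. Moreover:
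\begin{equation}\label{E:quad}
\parbox{0.85\textwidth}{The lifts of $\Si_B$ and $\Ga$ to $\Gr$ can be transported, by a distance at most $\tau^3$, to measures with densities $1$ and $f+O(\tau^{3/2})$ respectively.}
\end{equation}
To see this, spread each frame uniformly over its cell. This moves points by $O(\ep)$. The blocks then give the Liouville measure, up to a further displacement $O(\ep^2)$. The ellipsoids have $g$-size $\tau^2$, so they give the density $f+O(\tau^2)$. The anchors give a density $O(\tau^{3/2})$. If $C_1$ is large, the rounding errors are negligible, and so is the mass of $\Ga_0$ spread over balls of radius $\tau^3$.

\subsection{The positions of the necks}
Divide $Y$ and $\Ga$ into \emph{patches}, the Voronoi cells of maximal $\sqrt d$-separated sets. A \emph{scattered set} is obtained from a Poisson process of intensity $(cd)^{-k}$ by deleting every point that has another point within distance $cd$. Away from the boundary its intensity is $(1+O(d^2))e^{-\omega/k}(cd)^{-k}$. On $\Ga$ the relative error is $O(\tau^2)$. A \emph{stub} is a point of $\Si_0$ together with a unit normal $n$. Its \emph{centre} lies at distance $a_0\tau$ in the direction $n$. A neck will be a pair of stubs.

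On $Y$ take a scattered set of intensity asymptotic to $d^{-k}$. Complete each point $y_j$ to a uniformly random triple $\theta_j=(y_j,e_j,n_j)$. Independently, give it type I with probability $1/2$, type II with probability $1/(2s)$, and no type otherwise. Keep the points of type I with $\theta_j\in\Theta_s$ and those of type II with $\theta_j\in\Theta_1$. Each kept point defines a stub on every block.

\emph{Necks of type I.} For each $j$ of type I, take an independent random involution $\sigma_j$ associated with $\gamma^\tau_{\theta_j}$. Pair stub $j$ of the block $v$ with stub $j$ of the block $\sigma_jv$.

\emph{Necks of type II.} On $\Ga$ take a scattered set of intensity asymptotic to $\Lambda d^{-k}$, with uniformly random unit normals. We call these stubs \emph{candidates}. Partition the bundle of triples (point, oriented plane, unit normal) into \emph{classes}, the Voronoi cells of a maximal $\tau^2$-separated set. Assign a candidate to a class by transporting its plane and normal to its centre. Do the same for the block stubs of type II, but reverse both the orientation and the normal.

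Let $n_2$ be the number of points of type II on $Y$. The $C\tau^3$-neighbourhood of the boundary of a class has relative measure $O(\tau)$. So a class $c$ contains $(1+O(\tau))|\cI|n_2|c|$ block stubs. By \eqref{E:quad}, its expected number of candidates is
\begin{equation}\label{E:count}
(1+O(\tau))\,\Lambda d^{-k}|\cI|\Area(Y)f(c)|c| .
\end{equation}
We take $\Lambda$ large, depending on $\min f$, so that the second number is at least twice the first. Independently in each class, pair the block stubs with candidates by a uniformly random injection. The proof of Lemma \ref{L:random} shows that this is possible with high probability. Discard the unused candidates.

At every neck, use the coordinates $\exp_{z_v}$ of one of its blocks, recentred at $y_j$ and split as $T_{y_j}\times N_{y_j}$. The two sheets are oppositely oriented. Up to an error $O(\tau^2)$ in $C^3$ they are graphs $v_0^\pm$, with
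\begin{equation}\label{E:sheets}
v_0^-(0)=0,\quad v_0^+(0)=2a_0\tau n,\quad\partial v_0^\pm(0)=0,\quad \partial^2\ip{v_0^+-v_0^-}{n}(0)=-B .
\end{equation}
Here $B=A_n+r_eA_nr_e$ for type I and $B=A_n$ for type II. In both cases $|B^{-1}|\le C$.

Around each stub fix a smooth nonnegative bump of integral one at scale $d$, so that the supports are disjoint. For a normal field $u$, average $u$ against the bumps at the two stubs of a neck. Let $u^--u^+$ be the difference of these averages, where the two normal spaces are identified in the coordinates above. For type I this identification is $r_n$. Define
\[ \ip{\cK u}{u'}=\frac{2sd^k}{|\cI|\Area(Y)}\sum_{\text{necks}}\ip{C(n)(u^--u^+)}{u'^--u'^+},\qquad \cL=-J+\cK . \]
The operator $\cK=\cK_{\rm I}+\cK_{\rm II}$ is symmetric and uniformly bounded on every $L^r$.

\begin{lemma}\label{L:random}
The random choices can be made so that the following hold as $\tau\to0$.
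\begin{itemize}
\item[(i)] In each patch, the sum of the normals of the stubs is $O(d^{1/2}d^{-k/2})$.
\item[(ii)] In each patch the stubs of type II, with weights $2sd^k$, are equidistributed. On a block the limiting law is $d\theta|_{\Theta_1}$. On $\Ga$, the law per unit area of their partners $(z,\theta)$ is $f^{-1}$ times the disintegration of $dz\,d\theta|_{\Theta_1}$ over the tangent plane. The error against bounded Lipschitz functions is $o(1)$ times the area of the patch.
\item[(iii)] As operators $W^{1,p}(\Si_0)\to W^{-1,p}(\Si_0)$,
\[ \cK_{\rm I}=\sV-\sW+o(1),\qquad\cK_{\rm II}=\sV'+\mathcal R+o(1). \]
Here $\sV'=c/f$ on $\Ga$ and $\sV'=0$ on $\Si_B$. The operator $\mathcal R$ has no component from $\Ga$ to $\Ga$. The constant $c>0$ and the bound for $\mathcal R$ on $L^p$ do not depend on $s$.
\item[(iv)] $\Si_0$ becomes connected when the necks are attached.
\end{itemize}
\end{lemma}

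\begin{proof}
We use the matrix Hoeffding inequality \cite[Theorem 1.3]{Tropp}. It says that a sum of $N$ independent symmetric $D\times D$ matrices of norm at most one differs from its mean by more than $t$ with probability at most $2De^{-t^2/(32N)}$. A sum over a scattered set splits into boundedly many sums of independent bounded terms: cut the domain into pieces of size $d$, and colour them so that pieces of one colour are far apart on that scale.

A patch has $N\approx d^{-k/2}$ pieces. So a deviation of $d^{1/2}N$ has probability at most $CD\exp(-cd^{-1/2})$. Since $D$ and the number of patches are bounded by powers of $1/\tau$, all the estimates below hold together with high probability. Likewise, if $C_1$ is large, Chernoff's inequality shows that \eqref{E:count} is the actual number of candidates in every class.

Given the scattered sets, a candidate is used with probability $(1+O(\tau))\,c'/f$, for a number $c'$ common to all candidates. Its partner is then uniform among the block stubs of its class. Different candidates in one patch lie in different classes, so these choices are independent. This proves (ii). It also proves (i), because all the laws are even in $n$ up to relative errors $O(\tau)$.

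For (iii), replace the bump averages of $u$ and $u'$ by their means on patches. By the Poincar\'e inequality the error is $O(\sqrt d)\|u\|_{1,p}\|u'\|_{1,p'}$. The assertion on $\cK_{\rm II}$ then follows from (ii) and H\"older's inequality. On one patch of $Y$, $\cK_{\rm I}$ becomes the normalized sum of the symmetric operators $C(n_j)(1-r_{n_j}\otimes\sigma_j)$. This sum is $O(\sqrt d)$-close to its mean on $L^2$, and it is bounded on $L^\infty$. So it is $o(1)$-close to its mean on $L^p$. By \eqref{E:sigma} the mean gives $\sV-\Pi\sW\Pi+o(1)$. We may drop $\Pi$ by Lemma \ref{L:compact}, because $\sM_\delta(1-\Pi)=o(1)$ for fixed $\delta$.

In the same way, the average of all the $\sigma_j$ is $T+o(1)$ on $L^2$, where $T$ is the average of $U_{\gamma^\tau_\theta}$ over $\Theta_s$. Let $\chi$ be the indicator function of the set of blocks in a union of components. Then $\chi=T\chi+o(1)$. This also holds locally, as the operators have bounded range. By Lemma \ref{L:compact}, $\chi$ subconverges in $L^2_{\rm loc}(G)$ around any sequence of base points. The limit is an indicator function fixed by $T$ and by the mirrors, so it is constant by Lemma \ref{L:gen}.

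Since $M$ is connected, we may assume that $\sM_\delta\chi\to0$ uniformly, after replacing $\chi$ by $1-\chi$ if necessary. Then $\|\sM_\delta\chi\|_2^2=o(1)\|\chi\|_1=o(1)\|\chi\|_2^2$. For small $\delta$, Lemma \ref{L:compact} gives $\|\chi\|_2\le(\frac12+o(1))\|\chi\|_2$, so $\chi=0$. Each component of $\Ga$ is attached to a block by (ii). This proves (iv).
\end{proof}

\section{The linear estimate}\label{S:lin}

In this section we invert the linearized problem, uniformly in $\tau$. We first split a normal field into an ambient vector field and a remainder.

Fix $R_0$ large compared with $\sup_Y|y|$. For a vector field $X$ on $M$ put
\[ [X](x)=\sup_{B(x,R_0)}\Big(\ep|X|+\sum_{j=1}^5|\nabla^jX|\Big),\qquad \{X\}(x)=[X](x)+\sup_{B(x,R_0)}|X| . \]
Note that $\ep|X|+|\nabla X|=|X|_g+|\nabla X|_g$. Changing $R_0$ changes the $L^r$ norms of these functions by bounded factors.

Let $\varkappa$ be a radial bump of integral one on $\R^m$. For a normal field $w$ on $\Si_0$ define
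\[ \cS w(x)=\frac mq\Vol(M)\int_{\Si_B}\varkappa(\dist(x,F_0))\,\mathcal Pw, \]
where $\mathcal P$ is parallel transport to $x$. Every derivative of $\cS w$ is bounded by a local mean of $|w|$. The frames are equidistributed at scale $\ep^2$, so $\cS(Z^\perp)$ is the mollification of $Z$ up to $O(\ep^2\{Z\})$ in every $C^j$. Hence
\begin{equation}\label{E:S}
\|\{\cS w\}\|_r\le C\|w\|_r,\qquad\|\{Z-\cS(Z^\perp)\}\|_r\le C\|[Z]\|_r .
\end{equation}
To $w$ we associate the pair $(u,X)$ given by
\[ X=\cS w,\qquad u=w-X^\perp,\qquad\text{and we put}\quad \tn w_r=\|u\|_{1,r}+\|[X]\|_r . \]
For arbitrary pairs let
\[ \cQ\big((u,X),(u',X')\big)=\ip{\cL u+\cB X}{u'}+\ip u{\cB X'}+\cE(X,X')+\ep^2\ip{X_\fk}{X'}, \]
and let $\cQ(w,w')$ be its value on the associated pairs. The last two terms are the same as in Lemma \ref{L:macro}, and do not depend on $\ep$.

\begin{proposition}\label{P:linear}
If $s$ is fixed sufficiently large, then for all small $\tau$ and all $w\in W^{1,p}(\Si_0)$,
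\[ \tn w_p\le C\sup_{w'\neq0}\frac{\cQ(w,w')}{\tn{w'}_{p'}}. \]
Consequently $\cQ$ defines an isomorphism $W^{1,p}(\Si_0)\to W^{-1,p}(\Si_0)$.
\end{proposition}

\begin{proof}
For fixed $\tau$ the operator is a compact perturbation of $-\Delta$, so the second assertion follows from the first. We take $s$ so large that Proposition \ref{P:model} holds and Lemma \ref{L:macro} applies to $b=b(s)$. Write $\tn w=\tn w_p$. Let $\varrho$ denote the supremum in the statement plus a term $o(1)\tn w$.

\medskip\noindent\textbf{Step 1:} \textit{Separating the two equations.}

We claim that for every vector field $Z$,
\begin{equation}\label{E:gauge}
\big|\cQ\big((u,X),(Z^\perp,-Z)\big)\big|\le o(1)\tn w\,\|\{Z\}\|_{p'} .
\end{equation}
First, $-JZ^\perp=\cB Z+O(\tau^2\{Z\})$ by (V3), and $\cK Z^\perp=O(d\{Z\})$. So the terms containing $u$ cancel up to the stated error. Next consider $\ip{\cB X}{Z^\perp}$. The first term of \eqref{E:B} averages to zero over the frames of the blocks, and it is $O(\tau^2)$ on $\Ga$. By \eqref{E:quad} and integration by parts, the second term gives $\cE(X,Z)$ up to the stated error. Here we use that the horizontal derivatives of $f$ are $O(\ep)$. The Killing term is $O(\ep)$.

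Now $(w',0)=(u',X')+(X'^\perp,-X')$. Also, the pair associated with $Z^\perp$ is $(0,Z)+(Z_1^\perp,-Z_1)$, where $Z_1=Z-\cS(Z^\perp)$. So \eqref{E:S} and \eqref{E:gauge} give
\begin{gather}
\|\cL u+\cB X\|_{-1,p}\le C\varrho,\label{E:micro}\\
\big|\ip u{\cB Z}+\cE(X,Z)+\ep^2\ip{X_\fk}Z\big|\le C\varrho\,\|[Z]\|_{p'} .\label{E:macro}
\end{gather}

\medskip\noindent\textbf{Step 2:} \textit{Let $u_B=u|_{\Si_B}$. For small $\delta$, with $C$ independent of $\delta$,}
\begin{equation}\label{E:high}
\|u\|_{1,p}\le C\big(\|\sM_\delta u_B\|_p+\|[X]\|_p+\varrho\big).
\end{equation}

By Kato's inequality, the inverse of $-J+\sV$ on $\Si_B$ is dominated by that of the scalar operator $-\Delta-|A|^2+s|\Theta_{s,y}|$. The positive first Neumann eigenfunction on $Y$ extends to $\Si_B$. Using it as a barrier for one fixed $s$, we bound these inverses on $L^\infty$ for all larger $s$. On $L^2$ their norm is at most $1/\mu(s)$. So on $L^p$ it is at most some $\eta(s)\to0$, uniformly in $\tau$. In the same way, $(-J+\sV')^{-1}$ is bounded on $L^p(\Ga)$, independently of $s$. By local elliptic estimates, both inverses are bounded from $W^{-1,p}$ to $W^{1,p}$.

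By Lemma \ref{L:random}(iii), $(-J+\sV+\sV')u=\mathbf g-\mathcal Ru$, where $\mathbf g=\cL u+\sW u_B+o(1)u$. Hence
\begin{align*}
\|u\|_{L^p(\Ga)}&\le C'\|u_B\|_p+C\|\mathbf g\|_{-1,p},\\
\|u_B\|_p&\le C'\eta(s)\|u\|_p+C\|\mathbf g\|_{-1,p},
\end{align*}
with $C'$ independent of $s$. We fix $s$ so large that these imply $\|u\|_{1,p}\le C\|\mathbf g\|_{-1,p}$. Now \eqref{E:high} follows from \eqref{E:micro} and Lemma \ref{L:compact}.

\medskip\noindent\textbf{Step 3:} \textit{Locally, $X$ is nearly affine and $u$ is nearly its corrector.}

Let $\chi_{\nabla X}(z,y)$ be the first component of $\chi_E$ at $(I,y)$, where $E=z^{-1}(\nabla X)z$. Using \eqref{E:micro}, write $\cL u+\cB X=\bff_0+\dv\bff_1$ with $\|\bff_i\|_p\le C\varrho$. A subscript $x$ will denote a norm taken over $B(x,R_0)$, with the measure multiplied by $\Vol(M)$. Put
\begin{gather*}
a(x)=\|u\|_{1,p,x}+[X](x),\qquad e(x)=\|\bff_0\|_{p,x}+\|\bff_1\|_{p,x},\\
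D(x)=\|\sM_\delta(u_B-\chi_{\nabla X})\|_{p,x}+\sum_{j=2}^5\sup_{B(x,R_0)}|\nabla^jX| .
\end{gather*}

\textit{Claim: given $\delta,\vartheta>0$, there is $C$ such that for small $\tau$ and all $x$,}
\[ D(x)^p\le\int_M\frac{\vartheta\,a(x')^p+C\,e(x')^p}{(1+\dist(x,x'))^{m+1}}\,d\!\Vol(x'). \]

Suppose not. Take counterexamples with $\tau\to0$, $C\to\infty$ and $D(x)=1$. Then $e\to0$ locally, and $a(x')\le C_\vartheta(1+\dist(x,x'))^{(m+1)/p}$. Use normal coordinates at $x$. Subtract from $X$ the radially parallel field $X_0$ with the same value at $x$. Since $\ep|X_0|$ is bounded, the fields $\nabla X_0$, $\cB X_0$ and $\cS(X_0^\perp)-X_0$ are locally $O(\ep)$. The identity $X=\cS u+\cS(X^\perp)$ bounds all higher derivatives of $X$.

Pass to a subsequence. Then $X-X_0$ converges locally smoothly to some $X_\infty$, and $f$ converges to some $f_0(P)$. The fields $u_B$ converge weakly on $G\times Y$. The lifts to $\Gr$ of the vector measures $u\,d\!\Area|_\Ga$ converge to a measure with a density in $L^p_{\rm loc}$, by \eqref{E:quad}. These two limits form a field $u_\infty$, which satisfies the matching conditions by \eqref{E:sigma}.

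We claim that $\cL_\infty u_\infty+\cB X_\infty=0$. Restrict a smooth compactly supported field to $\Si_0$, patch it across the boundaries of the blocks, and use it as a test field. The terms with $J$ and $\cB$ pass to the limit. The term with $\cK_{\rm I}$ passes to the limit by Lemma \ref{L:random}(iii), applied after cutting off $u$ far from the support of the test field. For $\cK_{\rm II}$, move the operator onto the test field and replace $u$ by its means on patches. Then Lemma \ref{L:random}(ii) gives the third term of \eqref{E:energy}.

Since $p>m+1$, Corollary \ref{C:Liouville} gives $u_\infty+X_\infty^\perp=(X_1+Ex)^\perp+\chi_E$. The Euclidean limit of $\cS$ maps the left side to $X_\infty$, and it reproduces affine fields. It maps $\chi_E$ to a constant vector that depends equivariantly on $E$. This vector is zero, because $-I\in O(m)$. So $X_\infty=X_1+Ex$ and $u_\infty=\chi_E$. The fields $\sM_\delta u_B$ converge strongly, by Rellich's theorem. Hence $D(x)\to0$, a contradiction. This proves the claim.

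Integrating the claim over $x$ and renaming $\vartheta$, we obtain
\begin{equation}\label{E:D}
\|D\|_p\le\vartheta\tn w+C_{\vartheta,\delta}\,\varrho .
\end{equation}

\medskip\noindent\textbf{Step 4:} \textit{The equation for $X$.}

Let $\|Z\|_{W^{1,p'}(g)}\le1$. Let $\tilde Z$ be the mollification of $Z$ at a large fixed scale $\ell$. Then $\|[\tilde Z]\|_{p'}\le C$ and $\|Z-\tilde Z\|_{p'}\le C\ell$. The local supremum of $|\nabla^2\tilde Z|$ has $L^{p'}$ norm at most $C/\ell$.

So in $\ip u{\cB\tilde Z}$ we may keep only the first term of \eqref{E:B}, only on the blocks, and with $\nabla\tilde Z$ frozen at the base point of the frame. The cost is $(C/\ell+o(1))\tn w$. The remaining test field is Lipschitz in the frame. We may therefore replace $u_B-\chi_{\nabla X}$ by its image under $\sM_\delta$, at a cost of $C\delta\tn w$. Proposition \ref{P:model}(iii) now gives
\[ \Big|\ip u{\cB\tilde Z}+b\int_M\ip{\nabla^\circ X}{\nabla^\circ\tilde Z}\Big|\le C\big((\delta+\ell^{-1})\tn w+\|D\|_p+\varrho\big). \]
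Integration by parts gives $|\cE_b(X,Z-\tilde Z)|\le C\ell\|D\|_p+o(1)\tn w$. By \eqref{E:macro} and Lemma \ref{L:macro},
\[ \|X\|_{W^{1,p}(g)}\le C\big((\delta+\ell^{-1})\tn w+\ell\|D\|_p+\varrho\big). \]
On the other hand, \eqref{E:high} and the definition of $D$ give
\[ \tn w\le C\big(\|X\|_{W^{1,p}(g)}+\|D\|_p+\varrho\big). \]
These constants do not depend on $\delta$ or $\ell$. Choose $\delta$ and $\ell$, then $\vartheta$ in \eqref{E:D}, and finally $\tau$. All multiples of $\tn w$ on the right are absorbed.
\end{proof}

\section{The nonlinear problem}\label{S:nonlin}

In this section we attach the necks and solve the mean curvature equation by Schauder's fixed point theorem.

\begin{proof}[Proof of Theorem \ref{T:main}]
The argument has five steps.

\subsection*{Step 1: the unknowns}
We first prepare for Killing fields that do not preserve $h$. Let $\fk'$ be a complement of $\{K\in\fk:Kh=0\}$, with the inner product $\int_M(Kh)(K'h)$. In case (a), $\fk'=0$. For $\Upsilon\in\fk'$ let $h_\Upsilon=h\circ e^\Upsilon$. For a function $\phi$, let $\Psi_\phi(\Upsilon)\in\fk'$ represent the functional $K\mapsto\int_M\phi\,K(h_\Upsilon)$. Integration by parts gives $\Psi_{\phi_0}(\Upsilon)=-\Upsilon+O(|\Upsilon|^2)$.

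Fix an arbitrarily small $r_1>0$. Let $\phi(x)$ be the integral of $\phi_0$ over the $g$-ball of radius $r_0$ at $x$, divided by the Euclidean volume of such a ball. We choose the radius $r_0$ of the anchors so small that
\begin{equation}\label{E:anchor}
|\Upsilon+\Psi_\phi(\Upsilon)|\le r_1/2\qquad\text{for }|\Upsilon|\le r_1 .
\end{equation}

The unknowns are a normal field $w$ with associated pair $(u,X)$, a vector $t\in\R^k$ for each neck, and $\Upsilon$. They range over the set
\begin{equation}\label{E:set}
\tn w_p\le\tau^{1+4\al},\qquad\|u\|_{C^{2,\al}}\le\tau^{1-3\al},\qquad|t|\le t_*,\qquad|\Upsilon|\le r_1 .
\end{equation}
This set is convex, and it is compact when $w$ has the $C^2$ topology. By \eqref{E:p} and Morrey's inequality,
\begin{equation}\label{E:sup}
\|u\|_{C^\al}+\sup[X]\le\tau^{1+3\al}.
\end{equation}

The map $\varphi(x)=\exp_xX(x)$ is $C^1$-close to the identity with respect to $g$, so it is a diffeomorphism. Put
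\[ \hat g=\varphi^*(\ep^{-2}g),\qquad \hat h=\ep\,h_\Upsilon\circ\varphi . \]
The metric $\hat g$ is a smooth function of $(\ep X,\nabla X)$. So $\hat g=\ep^{-2}(g+L_Xg)+O([X]^2)$ in $C^4$.

Let $F_u=\exp_{F_0}u$. At each neck write its two sheets as graphs $v^\pm$, in the coordinates of \eqref{E:sheets}. Apply Lemma \ref{L:neck} for $(\hat g,\hat h)$ on the disc of radius $\rho$ about $t$, with $\zeta=C\rho$. The waist $\tau'$ and the axis $e$ are determined by
\begin{equation}\label{E:gap}
2a_0\tau'e=v^+(t)-v^-(t)=2a_0\tau n+u^+-u^-+O(\tau^{1+6\al}).
\end{equation}
The second equality follows from \eqref{E:sheets}, \eqref{E:set} and \eqref{E:tstar}. Attaching the cylinders gives a closed, connected, oriented, immersed submanifold $\hat\Si$, which is homologous to $\Ga_0$. By Lemma \ref{L:neck}(ii), \eqref{E:sheets} and \eqref{E:tstar}, at each neck
\begin{equation}\label{E:lambda}
\lambda=-Bt+o(t_*).
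\end{equation}

\subsection*{Step 2: the equation on the sheets}
Let $S$ be the sum of all the sources. On $F_u$, with the metric $\hat g$, put $\bR=-(\bH_{\hat h}+S)$. We regard $\bR$ as a normal field on $\Si_0$, by parallel transport and projection. Let $\bff=\cL u+\cB X-\bR$. We claim that
\begin{equation}\label{E:f}
\|\bff\|_{C^\al}\le\tau^{1-2\al},\qquad\|\bff\|_{-1,p}\le\tau^{1+5\al}.
\end{equation}
By (V1) and Taylor's formula, $\bff=\cK u+S+O(\tau^{2-6\al})$ in $C^\al$. By Lemma \ref{L:neck}(i), $S$ has size $O(\tau\log^k(1/\tau))$ at scale $\rho$. This gives the first bound.

The source on the lower sheet of a neck has unnormalized integral $\omega\tau'^{k-1}e+O(\tau^{k-1+6\al})$. The derivative of $x\mapsto|x|^{k-2}x$ at $n$ is $C(n)$. So \eqref{E:gap}, \eqref{E:sup} and \eqref{E:par} show that this integral is
\[ \omega\tau^{k-1}n+2sd^kC(n)(u^+-u^-)+O(d^k\tau^{1+6\al}). \]
The middle term cancels the integral of $\cK u$ at that stub. The same holds on the upper sheet. Since $\tau^{k-1}\le C\tau d^k$, Lemma \ref{L:random}(i) shows that the contributions of the stubs of a patch have mean $O(\tau\sqrt d+\tau^{1+6\al})$ on that patch. The Poincar\'e inequality at scale $\sqrt d$ then gives
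\[ \|\bff\|_{-1,p}\le C\big(\tau\sqrt d\,\log^k(1/\tau)+\tau^{1+6\al}\big). \]
As $\sqrt d\le C\tau^{1/6}$, this proves \eqref{E:f}.

\subsection*{Step 3: the first variation}
For a vector field $Z$, let $\hat Z=d\varphi^{-1}(\mathcal PZ)$, where $\mathcal P$ is parallel transport along $\exp_x(tX)$, $0\le t\le1$. With respect to $\hat g$, put
\[ \cF(Z)=-\int_{\hat\Si}\ip{\bH_{\hat h}}{\hat Z}=\int_{\hat\Si}\dv_{\hat\Si}\hat Z-\int_{\hat\Si}\hat h\ip\nu{\hat Z}. \]
We claim that
\begin{equation}\label{E:F}
\big|\cF(Z)-\ip u{\cB Z}-\cE(X,Z)\big|\le\tau^{1+5\al}\|[Z]\|_{p'} .
\end{equation}

Consider the first integrand, multiplied by the area element of $\hat g$. It is the derivative of the $k$-dimensional Jacobian of $\varphi$ in the direction $\mathcal PZ$. So it is a function on $\Gr$ that depends smoothly on $(\ep X,\nabla X)$ and linearly on $(\ep Z,\nabla Z)$. Its local $C^1$ norm is $O([Z])$, and it equals
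\[ \dv_PZ+\cE_P(X,Z)+O([X]^2[Z]). \]
We list the errors as multiples of $\|[Z]\|_1$.
\begin{itemize}
\item By Lemma \ref{L:neck}(iv), replacing $\hat\Si$ by $F_u$ costs $Cd^{-k}\tau^{k-1}\rho L^\al\le C\tau^{4/3-\al}$.
\item By (V2), replacing $F_u$ by $F_0$ produces the term $\ip u{\cB Z}$ and costs $C\tau^{2-6\al}$.
\item By \eqref{E:quad}, replacing $F_0$ by the density $1+f$ costs $C\tau^{3/2}$.
\end{itemize}
Since $1+f$ is stationary, what remains is $\cE(X,Z)$.

The second integral occurs only in case (b). It is the integral of a $k$-form $\beta$ with local $C^1$ norm $O([Z])$ and with $d\beta=O(\ep[Z])$. The cycle $\hat\Si-F_0$ bounds a chain whose normalized mass is locally bounded, so replacing $\hat\Si$ by $F_0$ costs $C\ep$. The ellipsoids cancel in pairs. The blocks contribute $O(\ep^2)$, because a form has zero mean on $\Gr$. The anchors contribute $O(\tau^{3/2})$. This proves \eqref{E:F}.

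The last argument also applies to the flux of $h_\Upsilon K$ through $\varphi(\hat\Si)$, for $K\in\fk'$. Since $\ep=o(\tau^{3/2})$, the anchors dominate. By the divergence theorem this flux, divided by a positive number that does not depend on the unknowns, is represented by
\begin{equation}\label{E:flux}
\hat\Psi=\Psi_\phi(\Upsilon)+o(1).
\end{equation}

\subsection*{Step 4: the fixed point}
Define $\bar t=t+B^{-1}\lambda$ at each neck, and $\bar\Upsilon=\Upsilon+\hat\Psi$. Using Proposition \ref{P:linear}, define $\bar w$ by
\[ \cQ(\bar w,w')=\ip\bff{u'}+\ip u{\cB X'}+\cE(X,X')-\cF(X')\qquad\text{for all }w'. \]
By \eqref{E:lambda}, \eqref{E:anchor} and \eqref{E:flux}, we have $|\bar t|\le t_*$ and $|\bar\Upsilon|\le r_1$. By \eqref{E:f} and \eqref{E:F}, $\tn{\bar w}_p\le C\tau^{1+5\al}$.

It remains to bound $\bar u$ in $C^{2,\al}$. Substitute $u'=w'-(\cS w')^\perp$ in the equation for $\bar w$. We find that
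\[ \ip{\cL\bar u+\cB\bar X-\bff}{w'}=l(\cS w'),\qquad\text{where}\quad |l(Z)|\le C\tau^{1+5\al}\|\{Z\}\|_{p'} . \]
Let $w'$ tend to a point mass or to a derivative of one. Since $\cS$ has a smooth kernel, \eqref{E:p} gives $\|\cL\bar u+\cB\bar X-\bff\|_{C^1}\le\tau$. Also $\|\cK\bar u\|_{C^\al}\le Cd^{-\al}\sup|\bar u|\le\tau$. The Schauder estimate for $J$ and \eqref{E:f} now give $\|\bar u\|_{C^{2,\al}}\le C\tau^{1-2\al}$.

So our map preserves the set \eqref{E:set}. It is continuous into $W^{1,p}$ by Lemma \ref{L:neck}, and hence into $C^2$ by compactness. Therefore it has a fixed point. There all the $\lambda$ vanish, $\hat\Psi=0$, and
\begin{equation}\label{E:fixed}
\ip\bR{u'}+\cF(X')+\ep^2\ip{X_\fk}{X'}=0\qquad\text{for all }w'.
\end{equation}

\subsection*{Step 5: the fixed point is a solution}
Off the neck discs, the field $\bH_{\hat h}$ of $\hat\Si$ is $-\bR$. On the necks it is controlled by Lemma \ref{L:neck}(iii). The discs occupy a fraction $O((\rho/d)^k)=o(1)$ of each patch. The Cauchy--Schwarz inequality therefore gives
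\begin{equation}\label{E:compare}
|\cF(Z)-\ip\bR{Z^\perp}|\le o(1)\|\bR\|_2\,\big\|\sup\nolimits_{B(\cdot,R_0)}|Z|\big\|_2 .
\end{equation}
Put $K=X_\fk$. By \eqref{E:fixed} and \eqref{E:S},
\begin{equation}\label{E:last}
\ip\bR{w'}+\ep^2\ip K{\cS w'}=o(1)\|\bR\|_2\|w'\|_2\qquad\text{for all }w'\in L^2 .
\end{equation}
Taking $w'=\bR$ gives $\|\bR\|_2\le C\ep^2\|K\|_2$.

For $K'\in\fk'$, the flux of $h_\Upsilon K'$ through $\varphi(\hat\Si)$ vanishes because $\hat\Psi=0$. It also vanishes if $K'\in\fk$ preserves $h_\Upsilon$, because then $h_\Upsilon K'$ is divergence free, and in case (b) $\hat\Si$ is null-homologous. For small $r_1$ these two subspaces span $\fk$. Killing fields have zero tangential divergence. Hence $\cF(Z)=0$ for the field $Z$ with $\varphi_*\hat Z=K$.

This field satisfies $\sup|Z-K|=o(1)\|K\|_2$. So \eqref{E:compare} gives $\ip\bR{K^\perp}=o(1)\|\bR\|_2\|K\|_2$. Now take $w'=K^\perp$ in \eqref{E:last}. Since $\cS(K^\perp)=K+O(\ep)\|K\|_2$, we get
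\[ \ep^2\|K\|_2^2\le o(1)\|\bR\|_2\|K\|_2\le o(1)\,\ep^2\|K\|_2^2 . \]
Thus $K=0$ and $\bR=0$.

By Lemma \ref{L:neck}(iii), $\bH_{\hat h}=0$ on all of $\hat\Si$. So $\hat\Si$ is smooth, by elliptic regularity. The submanifold $e^\Upsilon(\varphi(\hat\Si))$ has mean curvature $h$ with respect to $g$. It is connected and homologous to $\Ga_0$. By Lemma \ref{L:neck}(iv) and \eqref{E:quad}, the normalized varifold of $\varphi(\hat\Si)$ converges to the normalization of $1+f$ as $\tau\to0$. Since $r_1$ is arbitrarily small, the proof is complete.
\end{proof}

\appendix

\section{Construction of the building block}\label{A:block}

\begin{proof}[Proof of Proposition \ref{P:block}]
We cancel the mean curvature of the unit sphere with many half-necks that pull outward. In this proof $q=1$, $\tau$ is small, and $\rho^k=\tau^{k-1}$. Let $\{p_i\}\subset S^k$ be a maximal $10\rho$-separated set, with Voronoi cells $V_i$. The unknowns are a function $v$ of mean zero on $S^k$, a number $\mu$, and vectors $t_i\in\R^k$, with
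\[ \|v\|_{C^1}\le\tau^{10\al},\qquad\|v\|_{C^{2,\al}}\le\tau^{-3\al},\qquad|\mu|\le\tfrac12,\qquad|t_i|\le t_* . \]

Let $\Si_v=\{e^{v(p)}p:p\in S^k\}$ and $x_i=e^{v(p_i)}p_i$. Let $e_i$ be the unit vector near the outward normal for which $\Si_v$, as a graph over $e_i^\perp$, has slope $t_i$ at $x_i$. Here $e_i^\perp$ is identified with $p_i^\perp\cong\R^k$ by the shortest rotation. Define $\rho_i$ and $\tau_i$ by
\[ \rho_i=e^{v(p_i)}\rho,\qquad\omega\big(e^{-v(p_i)}\tau_i\big)^{k-1}=(1+\mu)k|V_i| . \]
Let $D^-$ be the disc of radius $\rho_i$ in $\Si_v$ about $x_i$. Let $D^+$ be its mirror image in the hyperplane $x_i+a_0\tau_ie_i+e_i^\perp$. Apply Lemma \ref{L:neck} with $\zeta=C\rho\tau^{-3\al}$. It gives a symmetric neck, a source $S_i$ on $\Si_v$, and $\lambda_i=-2t_i+o(t_*)$.

With $W=\sqrt{1+|\nabla v|^2}$ we have $e^v\ip\bH\nu=\dv(\nabla v/W)-k/W$. Let $\psi_i$ be $\rho^{-k}\psi(\exp_{p_i}^{-1}/\rho)$, normalized to have integral one, and let $f_1=k-\sum_ik|V_i|\psi_i$. Then
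\[ e^v\Big\langle\bH+\sum_iS_i,\nu\Big\rangle=\Delta v-(1+\mu)f_1+\mu k+E,\qquad\|E\|_{C^\al}\le C\tau^{15\al}. \]
Indeed, interpolation gives $\|\nabla v\|_{C^\al}\le C\tau^{9\al}$, so the nonlinear terms in the mean curvature are $O(\tau^{15\al})$. The error in Lemma \ref{L:neck}(i) is $O(\tau^{90\al})$ in $C^\al$. After scaling by $e^{-v(p_i)}$, the graph coordinates differ from normal coordinates on $S^k$ by an isometry and a relative error $O(\tau^{20\al})$. This contributes $O(\tau^{19\al})$.

The function $f_1$ is bounded, has mean zero on each $V_i$, and satisfies $\|f_1\|_{C^\al}\le C\tau^{-\al}$. The Green representation gives $\|\Delta^{-1}f_1\|_{C^1}\le C\rho\log(1/\rho)$. Let $\bar E$ be the mean of $E$. By Schauder estimates, the continuous map
\[ (v,\mu,t_i)\mapsto\Big(\Delta^{-1}\big((1+\mu)f_1-E+\bar E\big),\ -\bar E/k,\ t_i+\lambda_i/2\Big) \]
preserves our set of unknowns, which is convex and compact in the $C^2$ topology. At a fixed point, $\bH+\sum S_i=0$ and every $\lambda_i=0$.

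Replace each disc by the lower half of its neck. By Lemma \ref{L:neck}(iii) and (v), the result is minimal and extends by reflection across each waist. Near the waists it is $C^2$-close to a catenoid after scaling, so $\det A\ne0$ there.
\end{proof}

\section{Smoothing of stationary varifolds}\label{A:smooth}

\begin{proof}[Proof of Proposition \ref{P:smooth}]
Here we use the metric $g$. The \emph{stress} of a varifold is the symmetric tensor $T$ obtained by integrating the projection $P$ over the fibres of $\Gr$. Its first variation is $\int\ip T{\nabla X}$.

Let $\varkappa_r$ be a radial mollifier at scale $r$. Define $V_r$ by moving each $(x,P)$ by parallel transport along $\exp_x(tv)$, $0\le t\le1$, and averaging against $\varkappa_r(v)\,dv$. Then $V_r\to V$, and $V_r$ has a smooth stress $T_r$ and a smooth mass density.

For a vector field $X$, let $X_x(v)\in T_xM$ be the parallel transport of $X(\exp_xv)$, and let $X_r(x)=\int\varkappa_r(v)X_x(v)\,dv$. Differentiate in $x$, keeping $v$ parallel. The Jacobi equation shows that $\dv_PX_r$ is the average of the divergence of $X$ along the transported planes, plus two kinds of error terms. The first kind has the form $\varkappa_r(v)O(|v|^2)$, applied to $X$ and $\nabla X$. The second is $\int\varkappa_r(v)\,l(v)X_x(v)\,dv$, where $l$ is linear in $v$ and comes from the curvature. Now $v\varkappa_r(v)$ is the gradient of a compactly supported radial function of size $O(r^{2-m})$. So integration by parts in $v$ turns the second kind into kernels of that size, applied to $X$ and $\nabla X$.

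Since $\delta V(X_r)=0$, \eqref{E:growth} gives
\[ \delta V_r(X)=\int_M\ip{S_1}{\nabla X}+\ip{S_0}X,\qquad|S_0|+|S_1|\le Cr,\quad|\nabla S_1|\le C. \]
The left side vanishes on Killing fields. So we can solve the elliptic system
\[ \int_M\ip{L_Zg}{\nabla X}=-\delta V_r(X)\qquad\text{for all }X. \]
The solution $Z$ is smooth. Since $\|S_1\|_{C^{1/2}}\le Cr^{1/2}$, Schauder estimates give $|L_Zg|\le Cr^{1/2}$. The tensor $T_r+L_Zg$ is divergence free.

Lift $V_r$ to $\Fr$ through $z\mapsto z(\R^k)$, and convolve it on the fibres with a smooth approximate identity of $O(m)$. This gives a smooth $\varpi_0\ge0$. Let $\mathbb E$ be a thin ellipsoid, close to the doubled unit disc of $\R^k$. For fixed $r$, we can make the density generated by $(\mathbb E,\varpi_0)$ weakly close to $V_r$, with stress uniformly within $r^{1/2}$ of $T_r$.

The projections onto $k$-planes span the symmetric matrices. So the map that sends a symmetric tensor $Q$ to the stress generated by $\varpi(z)=\ip Q{z(\R^k)}$ is invertible, uniformly for thin $\mathbb E$. Hence there is a smooth $\varpi_1=O(r^{1/2})$ such that $\varpi_0+\varpi_1$ generates the stress $T_r+L_Zg$. A constant generates a constant density, which is stationary. So for small $r$, the function $\varpi=\varpi_0+\varpi_1+r^{1/4}$ is positive and generates a stationary density. These densities converge to $V$ as $r\to0$.
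\end{proof}

\begin{thebibliography}{99}
\bibitem{Allard} W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math.} 95 (1972).
\bibitem{Alm65} F.~J. Almgren, Jr. \emph{The theory of varifolds}. Mimeographed notes, Princeton, 1965.
\bibitem{AR} N. Alon and Y. Roichman. Random Cayley graphs and expanders. \emph{Random Structures Algorithms} 5 (1994).
\bibitem{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem{BW} C. Bellettini and N. Wickramasekera. The inhomogeneous Allen--Cahn equation and the existence of prescribed-mean-curvature hypersurfaces. arXiv:2010.05847.
\bibitem{CMSW} O. Chodosh, C. Mantoulidis, F. Schulze and Z. Wang. Generic regularity for minimizing hypersurfaces in dimension 11. Preprint, 2025.
\bibitem{CS} A.~C.-P. Chu and D. Stern. Minimal surface doublings and electrostatics for Schr\"odinger operators. arXiv:2509.18630.
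\bibitem{CM} D. Cioranescu and F. Murat. Un terme \'etrange venu d'ailleurs. In \emph{Coll\`ege de France Seminar, Vol. II}, Pitman, 1982.
\bibitem{DH} A. De Rosa and A. Halavati. The anisotropic Weyl law and Grassmannian equidistribution. arXiv:2610.18599.
\bibitem{Dey} A. Dey. Existence of multiple closed CMC hypersurfaces with small mean curvature. \emph{J. Differential Geom.} 125 (2023).
\bibitem{FP} S. Fakhi and F. Pacard. Existence result for minimal hypersurfaces with a non-zero finite number of planar ends. \emph{Manuscripta Math.} 103 (2000).
\bibitem{FF} H. Federer and W.~H. Fleming. Normal and integral currents. \emph{Ann. of Math.} 72 (1960).
\bibitem{GL} G. Gigante and P. Leopardi. Diameter bounded equal measure partitions of Ahlfors regular metric measure spaces. \emph{Discrete Comput. Geom.} 57 (2017).
\bibitem{KaMa} J. Kahn and V. Markovic. Immersing almost geodesic surfaces in a closed hyperbolic three manifold. \emph{Ann. of Math.} 175 (2012).
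\bibitem{Kap} N. Kapouleas. Complete constant mean curvature surfaces in Euclidean three-space. \emph{Ann. of Math.} 131 (1990).
\bibitem{KM} N. Kapouleas and P. McGrath. Generalizing the linearized doubling approach, I. \emph{Camb. J. Math.} 11 (2023).
\bibitem{LW} Y. Li and Z. Wang. Minimal hypersurfaces for generic metrics in dimension 8. arXiv:2205.01047.
\bibitem{Liu} Z. Liu. Area-minimizing submanifolds are not generically smooth, except for geodesics, minimal surfaces, and minimal hypersurfaces. arXiv:2607.24735.
\bibitem{MNS} F.~C. Marques, A. Neves and A. Song. Equidistribution of minimal hypersurfaces for generic metrics. \emph{Invent. Math.} 216 (2019).
\bibitem{Pitts} J.~T. Pitts. \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}. Princeton University Press, 1981.
\bibitem{SS} R. Schoen and L. Simon. Regularity of stable minimal hypersurfaces. \emph{Comm. Pure Appl. Math.} 34 (1981).
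\bibitem{SZ} A. Song and X. Zhou. Generic scarring for minimal hypersurfaces along stable hypersurfaces. \emph{Geom. Funct. Anal.} 31 (2021).
\bibitem{Thom} R. Thom. Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables. \emph{Comment. Math. Helv.} 28 (1954).
\bibitem{Tropp} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12 (2012).
\bibitem{White} B. White. Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents. arXiv:1901.05148.
\bibitem{ZZ19} X. Zhou and J.~J. Zhu. Min-max theory for constant mean curvature hypersurfaces. \emph{Invent. Math.} 218 (2019).
\bibitem{ZZ20} X. Zhou and J.~J. Zhu. Existence of hypersurfaces with prescribed mean curvature I -- generic min-max. \emph{Camb. J. Math.} 8 (2020).
\end{thebibliography}

\end{document}
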